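\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle\nabla #1,\nabla #2\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\title[Min-max minimal hypersurfaces in singular spaces]{Min-max minimal hypersurfaces in singular spaces with lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every noncollapsed $\RCD(N-1,N)$ space with $N\geq3$ contains a closed minimal hypersurface: its min-max width is the perimeter of a set that minimizes perimeter in all balls of a definite radius. This extends the Almgren--Pitts theorem to Alexandrov spaces of curvature at least $1$ and to noncollapsed limits of manifolds with $\Ric\geq N-1$.

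For an arbitrary lower Ricci bound we find a closed hypersurface of positive and finite area whose mean curvature vanishes in the sense of Laplacian comparison.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS}, every closed Riemannian manifold of dimension at least three contains a closed minimal hypersurface. Minimal hypersurfaces also make sense in $\RCD(K,N)$ spaces, the metric measure spaces with Ricci curvature at least $K$ and dimension at most $N$ in the synthetic sense. Mondino--Semola \cite{MS} have developed comparison and regularity theory there for boundaries that minimize perimeter in small balls.

One would like to know that a compact $\RCD$ space actually contains such a hypersurface. Minimization will not produce one in general, as the round sphere shows. The known min-max constructions deform varifolds by smooth vector fields and use curvature estimates for stable hypersurfaces, and neither tool is available. To our knowledge the question was open in every dimension $N\geq3$, even for Alexandrov spaces of curvature at least $1$. We answer it when the Ricci curvature is positive, and we find a weak solution in general. Below, $W>0$ is the one-parameter width of the space.

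\begin{theorem}[Existence with positive Ricci curvature]\label{thm:positive}
Let $(X,d,\cH^N)$ be an $\RCD(N-1,N)$ space with $N\geq3$ and $\cH^N(X)\geq v>0$. There is an open set $E\subset X$ with $\Per(E)=W$ that minimizes perimeter in every ball of radius $r_0=r_0(N,v)>0$. If $X$ has no boundary, then $\partial E$ is a topological $(N-1)$-manifold outside a closed set of Hausdorff dimension at most $N-3$.
\end{theorem}

The theorem applies to Alexandrov spaces of curvature at least $1$ \cite{Pet,ZZ}. It also applies to noncollapsed limits of manifolds with $\Ric\geq N-1$, and to the cross-sections of tangent cones of noncollapsed Ricci limit spaces of dimension at least four.

Write $d_\Sigma$ for the distance to a set $\Sigma$. A smooth closed hypersurface in a closed manifold is minimal if and only if $\Delta d_\Sigma\leq Cd_\Sigma$ off $\Sigma$ for some constant $C$. In this form the existence theorem needs no sign condition on the curvature.

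\begin{theorem}[Weak existence for any lower Ricci bound]\label{thm:general}
Let $(X,d,\cH^N)$ be a compact $\RCD(K,N)$ space with $K\in\RR$ and $N\geq2$. There is a closed set $\Sigma\subset X$ such that
\[
0<\lim_{h\to0}\frac{\cH^N(\{d_\Sigma<h\})}{2h}\leq W
\]
and $\Delta d_\Sigma\leq2\max\{-K,0\}\,d_\Sigma$ on $X\setminus\Sigma$ in the sense of distributions.
\end{theorem}

Both results hold for more general reference measures; see Theorems \ref{thm:distance} and \ref{thm:minimizing}. The closest earlier work on singular spaces is the following.
\begin{itemize}
\item Pogorelov \cite{Pog} found closed quasigeodesics on convex surfaces, and Chartier--de Mesmay \cite{CdM} found them on arbitrary polyhedral spheres. These results are two-dimensional.
\item Quotients of smooth manifolds by compact groups of isometries can be treated by equivariant min-max; see \cite{LW} and its references.
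\item Ding \cite{Ding} studied limits of minimal hypersurfaces in manifolds with a lower Ricci bound. This requires a smooth approximation of the space.
\item The Laplacian comparison in Theorem \ref{thm:general} is known, in sharp form, for the boundary of any given local minimizer \cite{MS,GMS}.
\end{itemize}

Our main tool is an idea of Chodosh--Liokumovich--Spolaor \cite{CLS}, which has its roots in Calabi--Cao \cite{CC}. They work with a single \emph{optimal nested} sweepout and show that its critical slice cannot be pushed down to both sides in two disjoint regions. Otherwise one could perform the two deformations in turn, always keeping one of the two gains, and the width would drop. In \cite{CLS} this restricts the singularities of a hypersurface whose regularity is already known from Almgren--Pitts theory. We use the same principle \emph{in place of} that regularity theory.

\subsection{Detailed description of results}
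Let $(X,d,\mm)$ be a compact $\RCD(K,N)$ space with $N<\infty$ and $\supp\mm=X$. A \emph{sweepout} is a path of Borel sets $\{A_t\}_{t\in[0,1]}$, continuous in $L^1(\mm)$, from $\emptyset$ to $X$. The width is
\[
W=\inf_{\{A_t\}}\ \sup_t\Per(A_t).
\]
A set $E$ of finite perimeter \emph{minimizes perimeter} in a ball $B$ if $\Per(E)\leq\Per(G)$ whenever $G\triangle E\subset B$. Instead of $\mm=\cH^N$, we only need an upper bound on volumes, with $n=2$ or $n=3$:
\begin{equation}\tag{$\mathrm V_n$}
\mm(B_r(x))\leq Vr^n\qquad\text{for all $x\in X$ and $r>0$.}
\end{equation}
Note that $(\mathrm V_3)$ implies $(\mathrm V_2)$. We write $f_\pm=\max\{\pm f,0\}$ and set
\[
\kappa=K/2\quad\text{if }K>0,\qquad\kappa=2K\quad\text{if }K\leq0.
\]

\begin{theorem}[A min-max signed distance function]\label{thm:distance}
Assume $(\mathrm V_2)$. There is a $1$-Lipschitz function $\rho$ on $X$, with $\Sigma:=\{\rho=0\}$ nonempty, such that:
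\begin{enumerate}
\item $|\nabla\rho|=1$ almost everywhere and $|\rho|=d_\Sigma$;
\item as $h\to0$, the measures $h^{-1}\one_{\{0<\pm\rho<h\}}\mm$ converge weakly to measures $\mu_\pm$ on $\Sigma$, not both zero, with $\mu_\pm(X)\leq W$;
\item there are finite signed measures $\nu_\pm\geq\kappa\rho_\pm\mm$, concentrated on $\{\pm\rho>0\}$, such that for every Lipschitz function $\zeta$,
\begin{equation}\label{e:laplace}
-\int\ip{\zeta}{\rho_\pm}\,d\mm=\int\zeta\,d\mu_\pm-\int\zeta\,d\nu_\pm .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}[Local minimality]\label{thm:minimizing}
Assume $K>0$ and $(\mathrm V_3)$. Let $\rho$ be as in Theorem \ref{thm:distance} and let $E=\{\rho<0\}$. Then:
\begin{enumerate}
\item $\Per(\{\rho<t\})\leq\Per(E)=W$ for every $t\in\RR$;
\item $\mu_+=\mu_-=\Per(E\,|\,\cdot)$, and the support of this measure is $\Sigma=\partial E$;
\item $E$ minimizes perimeter in every ball of radius $r_0$, where $r_0>0$ depends only on $K$, $N$, $V$ and a lower bound for $\mm(X)$.
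\end{enumerate}
\end{theorem}

For smooth manifolds with $\Ric>0$, it is known that the width is achieved with multiplicity one \cite{Zhou,KMN,Bel}. Minimizing properties at the singular points were obtained in \cite{CLS} and, at isolated singularities, by Bellettini--Marshall-Stevens \cite{BMS}. These arguments start from a hypersurface that is smooth outside a set of codimension seven. The radius in Theorem \ref{thm:minimizing} involves no upper curvature bound, and the proof uses no regularity theory for stable hypersurfaces.

\begin{remark}
Theorem \ref{thm:positive} is false for $N=2$. In the round $\mathbb{RP}^2$ any two closed geodesics meet and none of them separates, so no nontrivial set minimizes perimeter locally. Without positive curvature the min-max hypersurface can be one-sided even for a smooth metric in dimension at least three \cite{WZ}. For $K\leq0$ we prove no regularity for $\Sigma$ beyond what Theorem \ref{thm:distance} states, and we leave that question open.
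\end{remark}

\subsection{Overview of the proof}
We first construct the nested sweepout. Following Guaraco \cite{Gua}, we take a mountain pass solution $u$ of the Allen--Cahn equation. Its normalized energy is asymptotically at most $W$. For manifolds this comparison is in \cite{Dey}; we prove it by adapting the interpolation lemma of \cite{CLS} to functions. As in Evans--Soner--Souganidis \cite{ESS} and Ilmanen \cite{Ilm}, we then write $u=\tanh(z/\eps)$. The Bochner inequality gives a version of Modica's estimate \cite{Mod} for $z$ that retains the curvature term, and $\rho$ is the limit of $z$ as $\eps\to0$.

When $K>0$, the sets $\{\rho<t\}$ form an optimal nested sweepout, as in the smooth case \cite{Zhou}, and their perimeter drops quadratically in $t$. Suppose that $E$ could be improved in a small ball. The two disjoint regions of \cite{CLS} are now this ball and its complement. We hold the improvement fixed in the ball while the rest of $\Sigma$ crosses the critical level. Once the gain outside is large enough, it pays for undoing the improvement. The two regions are separated by a logarithmic cutoff, as in the catenoid estimate \cite{KMN}.

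Two ingredients make this work when nothing is known about the regularity of $\Sigma$. The first is an upper bound for the perimeter of a graph $\{\rho<\psi\}$, derived from \eqref{e:laplace} alone, which replaces the second variation formula. The second is a cruder deformation, which bounds area ratios and so replaces the monotonicity formula. The same deformations rule out cancellation, that is, the possibility that $\Per(E)<W$.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects the facts we use about $\RCD$ spaces and compares the Allen--Cahn mountain pass with the width. Theorem \ref{thm:distance} is proved in Section \ref{s:distance}. Section \ref{s:deform} contains the deformations and the proof of Theorem \ref{thm:minimizing}. In Section \ref{s:proofs} we deduce Theorems \ref{thm:positive} and \ref{thm:general}.

\section{Geometric preliminaries}\label{s:prelim}

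In this section and the next we assume $(\mathrm V_2)$, and $K$ is arbitrary.

\subsection{Notations}
We write $D$ for the diameter of $X$, $B_r(x)$ for the open ball, and $d_x$ for the distance to $x$. Integrals are taken with respect to $\mm$ unless another measure is shown. Sets are identified when they differ by a null set. We use the following standard facts.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P:calc} \emph{Calculus} \cite{AGS,Che,Gig,HK,Raj}. The space $X$ is geodesic and doubling, and it supports a $(1,1)$-Poincar\'e inequality. The Sobolev space $W^{1,2}(X)$ is a Hilbert space and embeds compactly in $L^2$. The pairing $\ip fg$ obeys the Leibniz and chain rules, and $|\nabla f|=0$ a.e.\ on each level set of $f$. For Lipschitz $f$, $|\nabla f|$ equals the local Lipschitz constant a.e. A Sobolev function with $|\nabla f|\leq L$ has an $L$-Lipschitz representative.

\item\label{P:lap} \emph{Laplacian.} It is defined by $\int\zeta\Delta f=-\int\ip\zeta f$ for all $\zeta\in W^{1,2}$. If $f$ and $\Delta f$ are bounded, then $f$ is Lipschitz \cite{AMS}. If also $f\geq0$ and $\Delta f\leq Cf$, then $f>0$ or $f\equiv0$. Indeed $f\geq e^{-Ct}e^{t\Delta}f$, and the heat kernel is positive \cite{JLZ}.

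\item\label{P:bochner} \emph{Bochner inequality} \cite{Sav}. If $f$ is Lipschitz and $\Delta f\in W^{1,2}$, then $|\nabla f|^2\in W^{1,2}$, and for every nonnegative $\eta\in W^{1,2}\cap L^\infty$,
\[
-\frac12\int\ip\eta{|\nabla f|^2}\geq\int\eta\big(\ip f{\Delta f}+K|\nabla f|^2\big).
\]

\item\label{P:per} \emph{Perimeter} \cite{Mir}. For $O$ open, $|Df|(O)$ is the $L^1_{\rm loc}$ relaxation of $\int_O|\nabla f|$ from locally Lipschitz functions. It is lower semicontinuous in $f$, depends only on $f|_O$, and extends to a Borel measure when it is finite. We write $\Per(A\,|\,\cdot)=|D\one_A|$ and $\Per(A)=\Per(A\,|\,X)$. A set and its complement have the same perimeter measure, and
\[
\Per(A\cup A'\,|\,\cdot)\leq\Per(A\,|\,\cdot)+\Per(A'\,|\,\cdot).
\]
For Lipschitz $\eta$,
\begin{equation}\label{e:leibniz}
|D(\eta\one_A)|(X)\leq\int|\eta|\,d\Per(A\,|\,\cdot)+\int_A|\nabla\eta|.
\end{equation}

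\item\label{P:balls} \emph{Balls.} The Bishop--Gromov inequality \cite{Stu} gives $C_0=C_0(K,N,D)$ with
\begin{equation}\label{e:annuli}
\mm\big(B_s(x)\setminus B_{s'}(x)\big)\leq C_0\,\frac{s-s'}{s}\,\mm(B_s(x)),\qquad0\leq s'<s\leq D+1.
\end{equation}
Hence spheres are null sets and $\Per(B_s(x))\leq C_0\mm(B_s(x))/s$. If $K\geq0$, this holds for all radii with $C_0=N$.
\end{enumerate}

Concentric balls form a sweepout, so $W<\infty$. Every sweepout contains a set of measure $\mm(X)/2$, so the Poincar\'e inequality gives
\begin{equation}\label{e:Wlower}
W\geq c\,\mm(X),
\end{equation}
where $c>0$ depends only on $K$, $N$ and an upper bound for $D$.

\subsection{Sweepouts by functions}
Let $F(s)=\frac12(1-s^2)^2$ for $|s|\leq1$ and $F(s)=2(|s|-1)^2$ for $|s|>1$. For $u\in W^{1,2}$ put
\[
e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{F(u)}\eps,\qquad J_\eps(u)=\int e_\eps(u),\qquad\sigma=\int_\RR\frac{dy}{\cosh^4y}=\frac43.
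\]
Let $c_\eps$ be the infimum of $\max J_\eps$ over all continuous paths in $W^{1,2}$ from the constant $-1$ to the constant $1$. To bound $c_\eps$, we approximate finitely many slices of a sweepout by functions and then join consecutive ones.

\begin{lemma}[Approximation of a slice]\label{l:recovery}
Let $A$ have finite perimeter and let $\eta,\delta>0$. For every small $\eps$ there is $u\in W^{1,2}$ with $|u|\leq1$,
\[
\|u-(2\one_A-1)\|_{L^1}\leq\delta\qquad\text{and}\qquad J_\eps(u)\leq\sigma\Per(A)+\eta.
\]
\end{lemma}

\begin{proof}
Fix $\theta\in(0,\frac14)$ with $\sigma(\Per(A)+2\theta)/(1-2\theta)<\sigma\Per(A)+\eta$. Choose a Lipschitz function $f$ with $\|f-\one_A\|_{L^1}\leq\theta\delta/8$ and $\int|\nabla f|\leq\Per(A)+\theta$. By approximating $|\nabla f|$ plus a small constant, we find a positive Lipschitz function $g$ with
\[
\frac12\int\Big(\frac{|\nabla f|^2}g+g\Big)\leq\Per(A)+2\theta.
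\]
Put $u_t=\tanh y$, where $y=(f-t)/(\eps g)$. Then
\[
e_\eps(u_t)\leq\frac1{2\eps\cosh^4y}\Big(\frac{(|\nabla f|+\eps|y||\nabla g|)^2}{g^2}+1\Big).
\]
At each point of $X$ we integrate in $t$, using $|dt|=\eps g\,|dy|$. This gives
\[
\int_\RR J_\eps(u_t)\,dt\leq\sigma(\Per(A)+2\theta)+O(\eps).
\]
So for small $\eps$ there is $t\in[\theta,1-\theta]$ with $J_\eps(u_t)\leq\sigma\Per(A)+\eta$. The set $\{|f-\one_A|\geq\theta/2\}$ has measure at most $\delta/4$. Outside it, $u_t\to2\one_A-1$ as $\eps\to0$, uniformly in the point and in $t\in[\theta,1-\theta]$. The $L^1$ bound follows.
\end{proof}

\begin{lemma}[Interpolation lemma]\label{l:interpolation}
Given $L>0$ and $\eta\in(0,1)$, there are $\delta,\eps_0>0$ with the following property. Let $\eps<\eps_0$, and let $u,v\in W^{1,2}$ take values in $[-1,1]$, with $J_\eps(u),J_\eps(v)\leq L$ and $\|u-v\|_{L^1}\leq\delta$. Then $u$ and $v$ are joined by a continuous path in $W^{1,2}$ on which $J_\eps\leq L+\eta$.
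\end{lemma}

\begin{proof}
Fix $r\in(0,\frac14)$ with $8C_0Vr\leq\eta/2$, and let $\eps\leq r$. For $x\in X$ and $-\eps\leq s\leq3r$, let $b_s$ be the truncation of $(s-d_x)/\eps$ to $[-1,1]$. By \eqref{e:annuli} and $(\mathrm V_2)$,
\[
J_\eps(b_s)\leq\eps^{-1}\mm(\{|d_x-s|<\eps\})\leq\eta/2.
\]
Also $b_{-\eps}\equiv-1$, and $b_{3r}=1$ on $B_{2r}(x)$. Suppose that $f$ and $f'$ take values in $[-1,1]$ and agree outside $B_{2r}(x)$. The continuous paths $\max\{f,b_s\}$ and $\max\{f',b_s\}$ start at $f$ and $f'$ and have the same endpoint. Thus
\begin{equation}\label{e:oneball}
\text{$f$ and $f'$ are joined by a path with }J_\eps\leq\max\{J_\eps(f),J_\eps(f')\}+\eta/2.
\end{equation}

Let $\mathcal I$ be the set of Sobolev functions lying between $\min\{u,v\}$ and $\max\{u,v\}$, and let $w$ minimize $J_\eps$ in $\mathcal I$. Cover $X$ by balls $B_r(x_1),\dots,B_r(x_k)$. We change $u$ into $w$ one ball at a time.

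Let $f\in\mathcal I$ satisfy $J_\eps(f)\leq L+1$, and fix $j$. The region $B_{2r}(x_j)\setminus B_r(x_j)$ contains at least $r/(2\eps)$ disjoint concentric annuli of width $\eps$. One of them, $S$, satisfies
\[
\int_S\Big(e_\eps(f)+e_\eps(w)+\frac{|f-w|^2}\eps\Big)\leq\frac{2\eps(2L+1)+4\delta}r=:\tau.
\]
Let $\chi$ be the $\eps^{-1}$-Lipschitz radial cutoff that equals $1$ inside $S$ and $0$ outside $S$. Put
\[
f'=\chi w+(1-\chi)f,\qquad f''=\chi f+(1-\chi)w.
\]
Off $S$ we have $e_\eps(f')+e_\eps(f'')=e_\eps(f)+e_\eps(w)$. On $S$, both $e_\eps(f')$ and $e_\eps(f'')$ are bounded by an absolute constant times the integrand above, because $\sqrt F$ is Lipschitz. Hence
\[
J_\eps(f')+J_\eps(f'')\leq J_\eps(f)+J_\eps(w)+C\tau.
\]
Since $f''\in\mathcal I$, we have $J_\eps(f'')\geq J_\eps(w)$, and therefore $J_\eps(f')\leq J_\eps(f)+C\tau$. The function $f'$ lies in $\mathcal I$ and equals $f$ outside $B_{2r}(x_j)$. It equals $w$ on $B_r(x_j)$ and wherever $f=w$.

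Choose $\eps_0$ and $\delta$ so that $kC\tau\leq\eta/2$. Starting from $u$, perform this step for $j=1,\dots,k$. We arrive at $w$ through functions of energy at most $L+\eta/2$, and consecutive ones are joined by \eqref{e:oneball}. The same argument joins $v$ to $w$.
\end{proof}

\begin{proposition}[Mountain pass solutions]\label{p:mp}
We have $\limsup_{\eps\to0}c_\eps\leq\sigma W$. For every small $\eps$ there is a Lipschitz function $u_\eps\colon X\to(-1,1)$ that changes sign and satisfies
\begin{equation}\label{e:AC}
\eps^2\Delta u_\eps=-2u_\eps(1-u_\eps^2),\qquad J_\eps(u_\eps)=c_\eps.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta\in(0,1)$, and let $\delta$ be given by Lemma \ref{l:interpolation} for $L=\sigma W+2\eta$. From a nearly optimal sweepout choose sets $\emptyset=A_0,A_1,\dots,A_l=X$ with $\sigma\Per(A_i)\leq\sigma W+\eta$ and $\mm(A_i\triangle A_{i+1})\leq\delta/6$. For small $\eps$, Lemma \ref{l:recovery} gives functions of energy at most $L$ within $\delta/3$ of $2\one_{A_i}-1$ in $L^1$. For $i=0$ and $i=l$ we use the constants $-1$ and $1$. Joining consecutive functions by Lemma \ref{l:interpolation} gives $c_\eps\leq\sigma W+3\eta$.

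The functional $J_\eps$ is $C^1$ and coercive. It satisfies the Palais--Smale condition because $W^{1,2}$ embeds compactly in $L^2$. Every path from $-1$ to $1$ contains a function of mean zero, and the minimum of $J_\eps$ on such functions is attained and positive. So $c_\eps>0=J_\eps(\pm1)$, and the mountain pass theorem gives a solution of $\eps^2\Delta u=F'(u)$ with $J_\eps(u)=c_\eps$.

Testing with $(\pm u-1)_+$ shows that $|u|\leq1$. By \ref{P:lap}, $u$ is Lipschitz, and the same fact applied to $1\pm u$ gives $|u|<1$. For small $\eps$ we have $u\not\equiv0$, since $J_\eps(0)\to\infty$. Finally $\int u(1-u^2)=0$, so $u$ changes sign.
\end{proof}

\section{A min-max signed distance function}\label{s:distance}

In this section we prove Theorem \ref{thm:distance}. Let $u=u_\eps$ be given by Proposition \ref{p:mp}. Define $z$, $q$ and $H$ by
\[
u=\tanh(z/\eps),\qquad q=|\nabla z|^2,\qquad H=\frac{2|u|}\eps(1-q).
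\]
The function $z$ is Lipschitz and vanishes somewhere. By the chain rule, \eqref{e:AC} becomes
\begin{equation}\label{e:z}
\Delta z=\frac{2u}\eps(q-1)=-\operatorname{sign}(z)H.
\end{equation}
In this section $C$ denotes constants independent of $\eps$.

\subsection{Preliminary results}

\begin{lemma}[Gradient estimate]\label{l:gradient}
For small $\eps$ we have $|z|\leq2D$ and, almost everywhere,
\[
q\leq1+C\eps,\qquad H\geq\kappa|z|-C\eps.
\]
\end{lemma}

\begin{proof}
By \ref{P:bochner} applied to $u$, we have $q\in W^{1,2}\cap L^\infty$. By \eqref{e:z}, $\Delta z\in W^{1,2}$, so \ref{P:bochner} applies to $z$ as well. Put $\omega=(1-u^2)^2$ and $\ell=\log\cosh(z/\eps)$, so that $0\leq\eps\ell\leq|z|$. Then
\[
\nabla\omega=-\frac{4u}\eps\,\omega\nabla z,\qquad
\ip z{\Delta z}=\frac{2u}\eps\ip zq+\frac2{\eps^2}(1-u^2)q(q-1).
\]
Use $\omega\eta$ as the test function in \ref{P:bochner}, where $\eta\in W^{1,2}\cap L^\infty$ is nonnegative. The terms containing $\ip zq$ cancel, leaving
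\begin{equation}\label{e:Bq}
-\frac12\int\omega\ip\eta q\geq\int\omega\eta\,q\Big(\frac2{\eps^2}(1-u^2)(q-1)+K\Big).
\end{equation}
We also have $\nabla\ell=u\nabla z/\eps$ and $\eps^2\Delta\ell=(1-u^2)q+2u^2(q-1)$. Integration by parts gives
\begin{equation}\label{e:Bl}
-\frac12\int\omega\ip\eta{(\eps^2\ell)}=\int\omega\eta\Big(\frac12(1-u^2)q-u^2(1+q)\Big).
\end{equation}

Let $\lambda>K_-$ and take $\eta=(q-1-\lambda\eps^2(1+\ell))_+$. Subtract $\lambda$ times \eqref{e:Bl} from \eqref{e:Bq}. Where $\eta>0$ we have $q-1>\lambda\eps^2$, so
\[
-\frac12\int\omega|\nabla\eta|^2\geq\int\omega\eta\,q\Big(\frac32\lambda(1-u^2)+\lambda u^2+K\Big)\geq(\lambda+K)\int\omega\eta.
\]
Hence $\eta=0$. Letting $\lambda\to K_-$, we obtain
\begin{equation}\label{e:q1}
q\leq1+K_-\eps^2(1+\ell).
\end{equation}
Since $z$ vanishes somewhere, $Z=\max|z|$ satisfies $Z^2\leq D^2(1+K_-\eps(\eps+Z))$. For small $\eps$ this gives $Z\leq2D$, and then $q\leq1+C\eps$.

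Suppose now that $K>0$. Let $\lambda=K/4$, take $\eta=(q-1+\lambda\eps^2\ell)_+$, and add $\lambda$ times \eqref{e:Bl} to \eqref{e:Bq}. Where $\eta>0$ we have $q-1>-\lambda\eps^2\ell\geq-\frac12$ for small $\eps$, and so $1+q\leq3q$. Moreover $(1-u^2)\ell=\ell e^{-2\ell}\leq\frac14$. Therefore
\[
-\frac12\int\omega|\nabla\eta|^2\geq\int\omega\eta\,q\Big(K-\frac\lambda2-3\lambda\Big)\geq\frac K{16}\int\omega\eta,
\]
and again $\eta=0$.

Together with \eqref{e:q1}, this shows that $1-q\geq\frac\kappa2\eps^2\ell-K_-\eps^2$ for either sign of $K$. Thus $H\geq\kappa|u|\eps\ell-2K_-\eps$. The function $\tanh|y|\,\log\cosh y-|y|$ is bounded on $\RR$, so $|u|\eps\ell=|z|+O(\eps)$. This proves the last estimate.
\end{proof}

Since $\int\Delta z=0$ and $H=0$ on $\{z=0\}$, we may define
\[
\Phi_\eps:=\int_{\{z>0\}}H=\int_{\{z<0\}}H.
\]
This is the flux of $\nabla z$ through the nodal set.

\begin{lemma}[The energy bounds the flux]\label{l:flux}
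We have $\limsup_{\eps\to0}\Phi_\eps\leq W$.
\end{lemma}

\begin{proof}
Put $a=(1-u^2)^2/(2\eps)$, so that $e_\eps(u)=a(1+q)$, and put
\[
b=\tfrac23-|u|+\tfrac13|u|^3=\tfrac13(1-|u|)^2(2+|u|).
\]
Testing \eqref{e:z} with $u-u^3/3$ gives
\[
\int2aq=\int\big(\tfrac23-b\big)H=\sigma\Phi_\eps-\int bH.
\]
Subtracting the energy, we find
\[
\sigma\Phi_\eps-c_\eps=\int\Big(a-\frac{2|u|b}\eps\Big)(q-1).
\]
The first factor lies in $[0,a]$, because $4s(2+s)\leq3(1+s)^2$ for $s\in[0,1]$. By Lemma \ref{l:gradient}, the right side is at most $C\eps\int a\leq C\eps c_\eps$. Now apply Proposition \ref{p:mp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:distance}}
By Lemma \ref{l:gradient}, along a sequence $\eps\to0$ the functions $z=z_\eps$ converge uniformly to a $1$-Lipschitz function $\rho$ that vanishes somewhere. The function $H$ is uniformly bounded below and its integral is uniformly bounded above. Hence $\|\Delta z_\eps\|_{L^1}=\|H\|_{L^1}\leq C$, and
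\[
\int|\nabla(z_\eps-z_{\eps'})|^2\leq C\|z_\eps-z_{\eps'}\|_{L^\infty}.
\]
So the convergence is strong in $W^{1,2}$.

On $\{|z|\geq\eps\}$ we have $|1-q|\leq C\eps|H|$. The set $\{|z|<\eps\}$ has measure at most $C\eps$, by the energy bound. Thus $q\to1$ in $L^1$, and $|\nabla\rho|=1$ a.e. In particular every level set of $\rho$ is null.

\smallskip
\emph{The measures.} We treat the sign $+$; the other is symmetric. Along a subsequence, $\one_{\{z>0\}}H\mm$ converges weakly to a signed measure $\bar\nu$. By Lemmas \ref{l:gradient} and \ref{l:flux}, $\bar\nu\geq\kappa\rho_+\mm$ and $\bar\nu(X)\leq W$. Let $\nu_+$ be the restriction of $\bar\nu$ to $\{\rho>0\}$. Since $\bar\nu$ is nonnegative on $\{\rho\leq0\}$, we have $\nu_+(X)\leq W$.

Let $\theta_h(s)=\min\{s_+/h,1\}$ and let $\zeta$ be Lipschitz. Test \eqref{e:z} with $\zeta\theta_h(z)$ and let $\eps\to0$. This gives
\[
\int\zeta\theta_h(\rho)\,d\nu_+=\frac1h\int_{\{0<\rho<h\}}\zeta+\int\theta_h(\rho)\ip\zeta\rho.
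\]
As $h\to0$, the left side tends to $\int\zeta\,d\nu_+$ and the last term tends to $\int\ip\zeta{\rho_+}$. So the middle term converges too. For $\zeta=1$ its limit is $\nu_+(X)$. Hence the weak limit $\mu_+$ exists, it is supported in $\Sigma$, it has mass $\nu_+(X)\leq W$, and \eqref{e:laplace} holds.

Testing \eqref{e:laplace} with $1-\theta_h(\pm\rho)$ gives
\[
\Big(\frac1h-|\kappa|h\Big)\mm(\{0<\pm\rho<h\})\leq\mu_\pm(X).
\]
The open set $\{|\rho|<h\}$ has positive measure and $\Sigma$ is null. Taking $h$ small, we see that $\mu_+$ and $\mu_-$ are not both zero.

\smallskip
\emph{The distance.} Clearly $|\rho|\leq d_\Sigma$. For $\alpha\in(0,1)$ let
\[
w=\big(\alpha\,d(\cdot,\{\rho\leq0\})-\rho_+\big)_+.
\]
This function vanishes on $\{\rho\leq0\}$, and $\ip w{\rho_+}\leq\alpha-1$ a.e.\ on $\{w>0\}$. Testing \eqref{e:laplace} with $w^j$, $j\geq2$, gives
\[
j(1-\alpha)\int w^{j-1}\leq-\int w^j\,d\nu_+\leq|\kappa|D^2\int w^{j-1}.
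\]
For large $j$ this forces $w=0$. Since $X$ is geodesic, $d(\cdot,\{\rho\leq0\})=d_\Sigma$ on $\{\rho>0\}$. Letting $\alpha\to1$, we get $\rho=d_\Sigma$ there. In the same way $-\rho=d_\Sigma$ on $\{\rho<0\}$. \qed

\section{Deformation Theorems and Proof of Theorem \ref{thm:minimizing}}\label{s:deform}

From now on $K>0$ and $(\mathrm V_3)$ holds. Then $\nu_\pm\geq0$, and by \ref{P:balls},
\begin{equation}\label{e:ballper}
\Per(B_s(x))\leq C_1s^2,\qquad C_1:=NV.
\end{equation}
Let $E=\{\rho<0\}$. Replacing $\rho$ by $-\rho$ and sets by their complements exchanges the two signs. We therefore state the deformations only for the positive side.

Write $A\sim A'$ if $A$ and $A'$ are joined by an $L^1$-continuous path of sets along which $\sup\Per<W$. This relation is symmetric and transitive. By the definition of the width,
\begin{equation}\label{e:notjoined}
\emptyset\not\sim X.
\end{equation}
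The path $s\mapsto A\cup B_s(x)$ and \eqref{e:ballper} show that
\begin{equation}\label{e:addball}
\Per(A)+C_1r^2<W\quad\Longrightarrow\quad A\sim A\cup B_r(x).
\end{equation}

\subsection{Graphs over $\Sigma$}
The functions $\min\{\rho_\pm/h,1\}$ converge in $L^1$ to $\one_{\{\pm\rho>0\}}$. By lower semicontinuity, $\Per(E\,|\,O)\leq\mu_\pm(\overline O)$ for every open set $O$. Applying this to shrinking neighborhoods of compact sets, we obtain
\begin{equation}\label{e:Plemu}
\Per(E\,|\,\cdot)\leq\mu_\pm.
\end{equation}

Let $\psi$ be Lipschitz with $|\nabla\psi|\leq\frac12$. Then $|\nabla(\rho-\psi)|\geq\frac12$ a.e., so $\{\rho=\psi\}$ is null. Hence $\{\rho<\psi\}$ varies continuously in $L^1$ when such a function $\psi$ varies continuously in the uniform norm.

\begin{lemma}[Perimeter of a graph]\label{l:graph}
Let $\psi,\zeta\geq0$ be Lipschitz, with $|\nabla\psi|\leq\frac12$ and $|\nabla\psi|^2\leq\zeta$ a.e. Then
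\begin{align*}
\Per(\{\rho<\psi\})\leq{}&\Per(E\,|\,\{\psi=0\})+\mu_+(\{\psi>0\})-\nu_+(\{\rho<\psi\})\\
&+\int\zeta\,d\mu_++\int|\nabla\zeta|.
\end{align*}
\end{lemma}

\begin{proof}
Put $\eta_h=\min\{(\psi-\rho_+)_+/h,1\}$ and $S_h=\{\rho>0\}\cap\{0<\psi-\rho<h\}$. Since $|\nabla\rho|=1$,
\[
-\ip{\eta_h}{\rho_+}=h^{-1}\one_{S_h}\big(1-\ip\psi\rho\big).
\]
Testing \eqref{e:laplace} with $\eta_h$ and with $\zeta\eta_h$ gives
\begin{align*}
\frac1h\int_{S_h}\big(1-\ip\psi\rho\big)&=\int\eta_h\,d\mu_+-\int\eta_h\,d\nu_+,\\
\frac1h\int_{S_h}\zeta\big(1-\ip\psi\rho\big)&\leq\int\zeta\,d\mu_++\int|\nabla\zeta|.
\end{align*}
Because $1-\ip\psi\rho\geq\frac12$, we have
\[
|\nabla(\rho-\psi)|\leq\frac{1+|\nabla(\rho-\psi)|^2}2=1-\ip\psi\rho+\frac{|\nabla\psi|^2}2\leq(1+\zeta)\big(1-\ip\psi\rho\big).
\]
So $\int_{\{\rho>0\}}|\nabla\eta_h|$ is at most the sum of the two right sides above.

The functions $f_h=(1-\eta_h)\one_{\{\rho>0\}}$ converge in $L^1$ to $1-\one_{\{\rho<\psi\}}$. By \eqref{e:leibniz},
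\[
|Df_h|(X)\leq\int(1-\eta_h)\,d\Per(E\,|\,\cdot)+\int\eta_h\,d\mu_+-\int\eta_h\,d\nu_++\int\zeta\,d\mu_++\int|\nabla\zeta|.
\]
On $\Sigma$, which carries $\Per(E\,|\,\cdot)$ and $\mu_+$, we have $\eta_h\to\one_{\{\psi>0\}}$ as $h\to0$. On $\{\rho>0\}$ we have $\eta_h\to\one_{\{\rho<\psi\}}$. The lemma follows by dominated convergence and lower semicontinuity.
\end{proof}

Taking $\psi$ constant and $\zeta=0$, and using \eqref{e:Plemu} when $t=0$, we get
\begin{equation}\label{e:parallel}
\Per(\{\rho<t\})\leq\mu_+(X)-\nu_+(\{\rho<t\})\leq W\qquad\text{for all }t\geq0.
\end{equation}
By symmetry $\Per(\{\rho<t\})\leq W$ for $t\leq0$ too. Thus the sublevel sets of $\rho$ form an optimal nested sweepout.

\subsection{Two deformations}
The first deformation lowers this sweepout if $\mu_+$ is very concentrated in some ball.

\begin{proposition}[Filling a ball]\label{p:fill}
For all $p\in X$, $r>0$ and $t\geq0$,
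\[
\Per\big(\{\rho<t\}\cup B_{6r}(p)\big)\leq W-\mu_+(B_r(p))+44C_1r^2.
\]
\end{proposition}

\begin{proof}
All balls are centered at $p$. If $B_r$ misses $\Sigma$, the claim follows from \eqref{e:ballper} and \eqref{e:parallel}. So assume that $B_r$ meets $\Sigma$.

Suppose first that $0<t\leq3r$. Let
\[
\chi=\min\{(d_p-\rho_+-r)_+/r,1\},\qquad\eta_h=\min\{(t-\rho_+)_+/h,1\},\qquad0<h<t.
\]
Then $\chi=0$ on $B_r$ and $\chi=1$ on $\{\rho<t\}\cap O$, where $O=\{d_p>5r\}$. Also $\ip\chi{\rho_+}\leq0$, since $|\nabla d_p|\leq1=|\nabla\rho|$. Testing \eqref{e:laplace} with $\chi\eta_h$ gives
\[
\int_O|\nabla\eta_h|\leq\frac1h\int_{\{t-h<\rho<t\}}\chi\leq\int\chi\,d\mu_+\leq W-\mu_+(B_r).
\]
Hence $\Per(\{\rho<t\}\,|\,O)\leq W-\mu_+(B_r)$. The perimeter measure of $\{\rho<t\}\cup B_{6r}$ is concentrated in $O$, so its mass is at most $W-\mu_+(B_r)+36C_1r^2$. The case $t=0$ follows by lower semicontinuity.

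Suppose next that $t\geq3r$. Then $B_{2r}\subset\{\rho<t\}$. Testing \eqref{e:laplace} with the function $\min\{(2r-d_p)_+/r,1\}$ gives
\[
\mu_+(B_r)-\nu_+(B_{2r})\leq\mm(B_{2r})/r\leq8C_1r^2.
\]
By \eqref{e:parallel}, $\Per(\{\rho<t\})\leq W-\mu_+(B_r)+8C_1r^2$. Adding the ball costs at most $36C_1r^2$.
\end{proof}

The second deformation is the main step. It shows that any gain in a small ball, however slight, can be kept while the rest of $\Sigma$ leaves the critical level.

\begin{proposition}[Holding a ball fixed]\label{p:pin}
Suppose that $\mu_+(X)=W\geq W_0>0$, and that $\mu_+(B_s(x))\leq\Lambda s^2$ for all $x\in X$ and $s>0$. There is $r_0=r_0(K,N,V,\Lambda,W_0)>0$ with the following property. If $r\leq r_0$, $G\triangle E\subset B_r(p)$ and
\[
\gamma:=\mu_+(B_{2r}(p))-\Per(G\,|\,B_{2r}(p))>0,
\]
then $G\sim X$.
\end{proposition}

\begin{proof}
All balls are centered at $p$. Put $c=\kappa W_0/8$, and fix $k\geq1$ so large that
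\begin{equation}\label{e:k}
\frac{300(\Lambda+V)}k\leq\frac c2\qquad\text{and}\qquad\frac{ck^2}2>C_1.
\end{equation}
Let $R=2e^kr$. Choose $r_0$ so that $18\Lambda R^2\leq W_0$ and $\kappa R^2\leq2$ whenever $r\leq r_0$.

\smallskip
\emph{Step 1: the gain outside $B_R$.} For $0<t\leq R$ let $T_t=\{0<\rho<t\}\setminus B_R$. We claim that
\begin{equation}\label{e:gain}
\nu_+(T_t)\geq ct^2.
\end{equation}
Let $\chi=\min\{(d_p+\rho_+-2R)_+/R,1\}$, so that $\ip\chi{\rho_+}\geq0$. Put $f=\chi\,(1-\rho_+^2/t^2)_+$. Then $0\leq f\leq1$ and $f=1$ on $\Sigma\setminus B_{3R}$. Since $\chi=0$ on $B_R\cap\{\rho<t\}$, the function $f$ vanishes on $\{\rho>0\}\setminus T_t$. Testing \eqref{e:laplace} with $f$ and using $\nu_+\geq\kappa\rho_+\mm$, we get
\[
\frac{W_0}2\leq\mu_+(X\setminus B_{3R})\leq\nu_+(T_t)+\frac2{t^2}\int_{T_t}\rho\leq\Big(1+\frac2{\kappa t^2}\Big)\nu_+(T_t)\leq\frac4{\kappa t^2}\,\nu_+(T_t).
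\]
This is \eqref{e:gain}.

\smallskip
\emph{Step 2: the cost of the cutoff.} Define
\[
\varphi=\min\Big\{\frac1k\Big(\log\frac{d_p}{2r}\Big)_+,1\Big\},\qquad
\beta(s)=\begin{cases}(2r)^{-2}&s\leq2r,\\ s^{-2}&2r\leq s\leq R,\\ (2R-s)_+R^{-3}&s\geq R.\end{cases}
\]
Then $\{\varphi=0\}=\{d_p\leq2r\}$ and $\varphi=1$ outside $B_R$. The function $\zeta_0=k^{-2}\beta(d_p)$ is Lipschitz, and $|\nabla\varphi|^2\leq\zeta_0$.

On $[2r,2R]$ we have $\beta\leq4s^{-2}$ and $|\beta'|\leq8s^{-3}$. Cover $B_{2R}\setminus B_{2r}$ by at most $4k$ annuli $B_{2s}\setminus B_s$ with $s\geq2r$. Each annulus contributes at most $16\Lambda$ to $\int\beta(d_p)\,d\mu_+$ and at most $64V$ to $\int|\beta'(d_p)|$. The ball $B_{2r}$ contributes at most $\Lambda$ to the first integral and nothing to the second. By \eqref{e:k},
\begin{equation}\label{e:cost}
\int\zeta_0\,d\mu_++\int|\nabla\zeta_0|\leq\frac{300(\Lambda+V)}k\leq\frac c2.
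\end{equation}

Let $t_1=kr\leq R$. For $0<t\leq t_1$ and $0\leq\lambda\leq1$, put
\[
\psi=t\big(\lambda+(1-\lambda)\varphi\big),\qquad E_{t,\lambda}=\{\rho<\psi\}.
\]
We have $|\nabla\psi|\leq t/(2kr)\leq\frac12$ and $T_t\subset E_{t,\lambda}$. Apply Lemma \ref{l:graph} with $\zeta=t^2\zeta_0$. By \eqref{e:Plemu}, \eqref{e:gain} and \eqref{e:cost},
\begin{align}
\Per(E_{t,\lambda})&\leq W-\tfrac12ct^2,\label{e:Etl}\\
\Per(E_{t,0})&\leq\Per(E\,|\,B_{2r})+\mu_+(X\setminus B_{2r})-\tfrac12ct^2.\label{e:Et0}
\end{align}
With $E_{0,0}=E$, the second inequality also holds for $t=0$.

\smallskip
\emph{Step 3: the path.} For $0\leq t\leq t_1$, let $G_t$ equal $G$ in $B_{2r}$ and $E_{t,0}$ outside. The set $E_{t,0}$ equals $E$ in $B_{2r}$, and $G_t$ equals $E_{t,0}$ outside $B_r$. By locality and \eqref{e:Et0},
\[
\Per(G_t)=\Per(E_{t,0})-\Per(E\,|\,B_{2r})+\Per(G\,|\,B_{2r})\leq W-\gamma-\tfrac12ct^2.
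\]
Therefore $G=G_0\sim G_{t_1}$.

By \eqref{e:k}, $\frac12ct_1^2>C_1r^2$. So \eqref{e:addball} applies to both $G_{t_1}$ and $E_{t_1,0}$, and
\[
G_{t_1}\sim G_{t_1}\cup B_r=E_{t_1,0}\cup B_r\sim E_{t_1,0}.
\]
Letting $\lambda$ run from $0$ to $1$ and using \eqref{e:Etl}, we get $E_{t_1,0}\sim\{\rho<t_1\}$. Finally, \eqref{e:parallel} and \eqref{e:gain} give $\Per(\{\rho<t\})\leq W-ct_1^2$ for all $t\geq t_1$. Hence $\{\rho<t_1\}\sim X$.
\end{proof}

\subsection{Cancellation}
So far $\Sigma$ might contain sheets with $E$ on both sides or on neither, and $E$ might even be empty. We now exclude this.

\begin{proposition}[Cancellation does not occur]\label{p:cancel}
We have $\Per(E)=W$ and $\mu_+=\mu_-=\Per(E\,|\,\cdot)$.
\end{proposition}

\begin{proof}
By \eqref{e:Plemu} and $\mu_\pm(X)\leq W$, it is enough to rule out $\Per(E)<W$. Assume this inequality. We claim that $E\sim X$.

If $\mu_+(X)<W$, the claim follows from \eqref{e:parallel}. So let $\mu_+(X)=W$, and choose $r_1>0$ with $\Per(E)+36C_1r_1^2<W$.

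Suppose that $\mu_+(B_r(p))>44C_1r^2$ for some $p$ and some $r\leq r_1$. Then \eqref{e:addball} and Proposition \ref{p:fill} give $E\sim E\cup B_{6r}(p)\sim X$.

Otherwise, Proposition \ref{p:pin} applies with $\Lambda=\max\{44C_1,W/r_1^2\}$. The measure $\mu_+-\Per(E\,|\,\cdot)$ is nonnegative and nonzero. Take $p$ in its support, $r=r_0$ and $G=E$. Then $\gamma>0$, so $E\sim X$.

This proves the claim. By symmetry $E\sim\emptyset$, which contradicts \eqref{e:notjoined}.
\end{proof}

\subsection{Area ratios}
Write $\mu=\mu_+=\mu_-=\Per(E\,|\,\cdot)$.

\begin{lemma}[Upper and lower area bounds]\label{l:density}
For all $p\in X$ and $r>0$ we have $\mu(B_r(p))\leq80C_1r^2$. If $p\in\Sigma$, then $\mu(B_r(p))>0$.
\end{lemma}

\begin{proof}
Suppose that $\mu(B_r(p))>80C_1r^2$, and write $B=B_{6r}(p)$. Proposition \ref{p:fill} and its version for the negative side give
\[
E\cup B\sim X,\qquad E\setminus B\sim\emptyset,\qquad\Per(E\setminus B)<W-36C_1r^2.
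\]
By \eqref{e:addball}, $E\setminus B\sim E\cup B$. This contradicts \eqref{e:notjoined}.

Now let $p\in\Sigma$ and $\chi_\pm=(r-d_p-\rho_\pm)_+$, so that $\ip{\chi_\pm}{\rho_\pm}\leq0$. Testing \eqref{e:laplace} with $\chi_\pm(r-\rho_\pm)_+$ gives
\[
\int_{\{\pm\rho>0\}}\chi_\pm\leq r^2\mu(B_r(p)).
\]
Since $|\rho|\leq d_p$, we have $\chi_\pm\geq r/2$ on $B_{r/4}(p)$. Adding the two inequalities, we find $\mu(B_r(p))\geq\mm(B_{r/4}(p))/(4r)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:minimizing}}
Assertion (1) follows from \eqref{e:parallel}, its version for the negative side, and Proposition \ref{p:cancel}. By Lemma \ref{l:density} and the locality of the perimeter,
\[
\Sigma\subset\supp\mu\subset\partial E\subset\Sigma.
\]
With Proposition \ref{p:cancel}, this gives (2).

For (3), let $r_0$ be given by Proposition \ref{p:pin} with $\Lambda=80C_1$, as Lemma \ref{l:density} allows. The diameter is bounded in terms of $K$ and $N$ \cite{Stu}. So by \eqref{e:Wlower} we may take $W_0$, and hence $r_0$, to depend only on the stated data.

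Suppose that $G\triangle E\subset B_{r_0}(p)$ and $\Per(G)<\Per(E)$. By locality,
\[
\Per(G\,|\,B_{2r_0}(p))<\mu(B_{2r_0}(p)).
\]
Proposition \ref{p:pin} gives $G\sim X$, and its version for the negative side gives $G\sim\emptyset$. This contradicts \eqref{e:notjoined}. \qed

\section{Proof of Theorems \ref{thm:positive} and \ref{thm:general}}\label{s:proofs}

In an $\RCD(K,N)$ space with $\mm=\cH^N$, the measure of a ball is at most that of a ball of the same radius in the $N$-dimensional model space \cite{DG}.

\subsection{Proof of Theorem \ref{thm:general}}
Since $X$ is compact and $N\geq2$, condition $(\mathrm V_2)$ holds. Let $\Sigma$ be given by Theorem \ref{thm:distance}. Then $d_\Sigma=\rho_++\rho_-$, and
\[
\lim_{h\to0}\frac{\cH^N(\{d_\Sigma<h\})}{2h}=\frac{\mu_+(X)+\mu_-(X)}2\in(0,W].
\]
Adding the two identities \eqref{e:laplace} shows that $\Delta d_\Sigma=-\nu_+-\nu_-\leq-\kappa d_\Sigma$ on $X\setminus\Sigma$. Finally, $-\kappa\leq2\max\{-K,0\}$. \qed

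\subsection{Proof of Theorem \ref{thm:positive}}
The space is compact, with diameter at most $\pi$ \cite{Stu}. If $\omega_N$ denotes the volume of the Euclidean unit ball, then
\[
\cH^N(B_r(x))\leq\omega_N\min\{r,\pi\}^N\leq\omega_N\pi^{N-3}r^3.
\]
So $(\mathrm V_3)$ holds with $V=V(N)$, and Theorem \ref{thm:minimizing} provides $E$ and $r_0(N,v)$.

For the last assertion we use the regularity theorem of Mondino--Semola \cite{MS}, which states the following. Let $(X,d,\cH^N)$ be an $\RCD(K,N)$ space, and let $E$ minimize perimeter in a ball $B_{2r}(x)$ disjoint from the boundary of $X$. Then $\supp\Per(E\,|\,\cdot)\cap B_r(x)$ has a relatively open subset that is an $(N-1)$-manifold with bi-H\"older charts, and whose complement has Hausdorff dimension at most $N-3$. In our case $\supp\Per(E\,|\,\cdot)=\partial E$, and we conclude by covering this set with finitely many balls of radius $r_0/2$. \qed

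\end{document}
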